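# The crossing number of the complete graph on a surface of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the crossing number of $K_n$ on the orientable surface of genus $g$ is
$$(1+o(1))\,\frac{n^4}{16\pi^2g}\,\log^2\min\Big(g,\frac{n^2}{g}\Big)$$
whenever $g\to\infty$ and $n^2/g\to\infty$. More generally, we prove a crossing lemma for surfaces with the optimal logarithmic factor and the optimal constant. We also determine the optimal constant for non-homotopic multigraphs in the plane.

## 1. Introduction

Let $\operatorname{cr}_g(G)$ be the least number of crossings in a drawing of a simple graph $G$ on the closed orientable surface $\Sigma_g$ of genus $g$. Throughout, $G$ has $n$ vertices and $m$ edges, and logarithms are natural.

### Previous results

Formulas for $\operatorname{cr}_g(K_n)$ are available at the two ends of the range of $g$. The case $g=0$ is the Harary–Hill conjecture, for which a proof appeared in 2026 [OAI, Ba]. Sun [Su] treated $g$ next to the genus of $K_n$, which is about $n^2/12$. In between, the best results were as follows.

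* Shahrokhi, Sýkora, Székely and Vrt'o [SSSV] proved $\operatorname{cr}_g(G)=O(m^2\log^2g/g)$ for $g\ge2$. They also proved $\operatorname{cr}_g(G)=\Omega(m^2/g)$ when $m\ge8n$ and $n^2/m\le g\le m/64$.
* Hubard, de Mesmay and Parlier [HMP] proved $\operatorname{cr}_g(G)\ge B(\varepsilon)\,m^2\log^2g/g$ when $m\ge10^6\max(n^{3/2},\,ng,\,n^2/g^{1/2-\varepsilon})$. For complete graphs they give $B=10^{-4}$.

These determine the order of magnitude of $\operatorname{cr}_g(K_n)$ when $n$ is a large multiple of $g$. In [HMP] two problems are left open: to find the exact constants, and to understand the phase transitions of the crossing number as $m$ grows relative to $n$ and $g$.

Pach, Tardos and Tóth [PTT] studied the least number $\operatorname{cr}(n,m)$ of crossings of a multigraph drawn in the plane with no trivial loop and no two homotopic edges. They proved
$$\frac{m^2}{24n}\le\operatorname{cr}(n,m)\le30\,\frac{m^2}{n}\log_2^2\frac mn\qquad(n\ge 2,\ m>4n).$$
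The constant $30$ can be replaced by $1+o(1)$ when $n$ and $m/n$ tend to infinity. Hubard and Parlier [HP] found the order of magnitude for fixed $n$. For $m\ge e^6(t+1)$ arcs on a punctured surface of Euler characteristic $-t$, their lower bound is
$$\frac{m^2}{512\,t}\Big(\log^2\frac{m}{e^6(t+1)}-256\,t\Big).$$

### New results

**Theorem 1.** If $g\to\infty$ and $n^2/g\to\infty$, then
$$\operatorname{cr}_g(K_n)=(1+o(1))\,\frac{n^4}{16\pi^2g}\,\log^2\min\Big(g,\frac{n^2}{g}\Big).$$

**Theorem 2.** Put $D=mg/(n+g)^2$.

(a) If $D\ge e^{27}$, then every graph with $n$ vertices and $m$ edges satisfies
$$\operatorname{cr}_g(G)\ge\frac{m^2}{4\pi^2g}\,(\log D-2\log\log D-20)^2 .$$

(b) If $m\le\binom n2$ and $D\to\infty$, then the minimum of $\operatorname{cr}_g(G)$ over these graphs is
$$(1+o(1))\,\frac{m^2\log^2D}{4\pi^2g}.$$

(c) If also $\log(n^2/m)=o(\log D)$, then this formula gives $\operatorname{cr}_g(G)$ for every such graph.

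For $n\ge g$, the logarithmic factor therefore appears as soon as $m/(n^2/g)\to\infty$, and it equals $\log^2(mg/n^2)$. Part (c) covers all graphs of positive edge density, including balanced complete bipartite graphs. We make no claim about the constant when $D$ is bounded, and in particular when $g$ is fixed.

Let $P\subset\Sigma_g$ be finite and nonempty, let $S=\Sigma_g\setminus P$, and suppose that $t=-\chi(S)\ge1$. An *arc* is an unoriented path, not necessarily simple, with endpoints in $P$ and interior in $S$. Homotopies are through arcs. An arc is *essential* if it cannot be shrunk to a puncture. An *arc system* is a finite set $\mathcal A$ of essential, pairwise non-homotopic arcs. We write $\operatorname{cr}(\mathcal A)$ for its number of crossings, counted with multiplicity and including self-crossings.

**Theorem 3.** (a) If $\mathcal A$ is a system of $m\ge t$ arcs and $L=\log(m/t)$, then
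$$\operatorname{cr}(\mathcal A)\ge\frac{m^2}{2\pi^2t}\,L(L-18).$$

(b) Uniformly in $n\ge2$, as $m/n\to\infty$,
$$\operatorname{cr}(n,m)=(1+o(1))\,\frac{m^2\log^2(m/n)}{2\pi^2(n-1)}.$$

### Method and credit

The proof of the lower bound resembles an argument of Aougab, Biringer and Gaster [ABG]. They bound the size of a system of curves by comparing two inequalities.

1. There is a length function, adapted to the system, for which the total length is at most $4\sqrt{2|\chi|\cdot\operatorname{cr}}$. Following Aougab and Souto [AS], they obtain it from a circle packing and the Cauchy–Schwarz inequality.
2. The number of curves of length at most $\lambda$ is bounded by $|\chi|$ times an exponential in $\lambda$.

They also add a puncture to the surface in order to work with arcs. Circle packings were later used in [HP, HMP], but they lose a constant factor. We use a different length function. For our length, the first inequality holds with $\pi$ in place of $4$, up to an error that we control by adding punctures.

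To prove this we charge each crossing to the places where two paths separate in a trivalent tree, and then count integer partitions. Parlier [Pa], building on work of Birman–Series, Cohen–Lustig and Torkaman [To], uses such an encoding by binary words and partitions to count multicurves on a fixed surface. His exponent is within a factor $\sqrt2$ of the known lower bound for that problem. Here we need an inequality for the entropy of an arc system that is uniform in the topology and loses no constant.

The upper bound uses random geodesic drawings on hyperbolic surfaces, as in [HMP]. A nearly optimal spectral gap gives nearly optimal typical distances, as in [GK]. The one deep result we use is the spectral gap theorem of Magee, Puder and van Handel [MPH], stated in Section 4.

## 2. A length inequality for arcs

Put $\varphi(a,b)=(a+b)\log(a+b)-a\log a-b\log b$, with $0\log0=0$.

**Lemma 4.** For nonnegative integers $a_1,b_1,\dots,a_k,b_k$,
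$$\sum_i\varphi(a_i,b_i)\le\pi\sqrt{2Q/3},\qquad\text{where}\quad Q=\sum_{i<j}a_ib_j+\frac12\sum_ia_ib_i .$$

*Proof.* For a large integer $N$, consider the binary words made of $k$ consecutive blocks, where block $i$ has $Na_i$ zeros and $Nb_i$ ones. By Stirling's formula there are $\exp\big(N\sum_i\varphi(a_i,b_i)+O(\log N)\big)$ of them.

The *weight* of a word is the number of pairs of positions in which a zero precedes a one. Reversing every block turns weight $N^2Q+s$ into weight $N^2Q-s$. So at least half of the words have weight at most $N^2Q$.

A word with given numbers of zeros and ones is determined by listing, for each one, the number of zeros before it. The nonzero entries of this monotone list form a partition of the weight. An integer $j$ has at most $e^{\pi\sqrt{2j/3}}$ partitions [Ap, Theorem 14.5]. Hence there are at most $2(N^2Q+1)e^{\pi N\sqrt{2Q/3}}$ words. Take logarithms, divide by $N$, and let $N\to\infty$. ∎

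### Chords and the dual tree

Let $\mathcal A$ be a system of $m$ arcs on $S$. Choose a complete hyperbolic metric of finite area, so that $S=\mathbb H/\Gamma$. We use the following standard facts.

A lift of an essential arc joins two distinct parabolic points of the circle $\partial\mathbb H$. The $\Gamma$-orbit of this pair of points determines the homotopy class of the arc. No nontrivial element of $\Gamma$ preserves such a pair. We may therefore identify the lifts of the arcs of $\mathcal A$ with their pairs of endpoints, which we call *chords*.

Two chords are *linked* if their four endpoints are distinct and alternate on the circle. The corresponding lifts must then meet. A crossing in $S$ determines a single orbit of pairs of lifts, so
$$\#\{\Gamma\text{-orbits of unordered linked pairs of chords}\}\le\operatorname{cr}(\mathcal A).\tag{1}$$

Fix an ideal triangulation of $S$. It has $2t$ triangles and $3t$ edges. It lifts to a tessellation of $\mathbb H$ whose vertices are the parabolic points. The dual graph of this tessellation is a trivalent tree, and $\Gamma$ acts freely on its directed edges with $6t$ orbits.

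A directed edge $e$ of the tree crosses one side of the tessellation. Let $J(e)\subset\partial\mathbb H$ be the interval in front of that side. We take it half-open, containing its first endpoint in the counterclockwise direction. Write $\bar e$ for the reverse of $e$. Label the two successors $e_0,e_1$ of $e$ so that
$$J(\bar e),\quad J(e_0),\quad J(e_1)$$
partition the circle in this counterclockwise order.

Each $x\in\partial\mathbb H$ determines an end of the tree, reached by following edges $e$ with $x\in J(e)$. The diameters of these intervals tend to zero, so distinct points determine distinct ends. Thus every chord determines a line in the tree. The line from $x$ to $y$ traverses $e$ exactly when $x\in J(\bar e)$ and $y\in J(e)$.

### The length function

Call a pair $(x,e)$ *initial* if $x$ is a vertex of a triangle and $e$ leaves that triangle through the side opposite $x$. For fixed $x$, the intervals $J(e)$ of the initial pairs partition $\partial\mathbb H\setminus\{x\}$.

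There are $6t$ orbits of initial pairs, one for each corner $c$ of the triangulation. Choose representatives $(x_c,e_c)$, and let $n_c$ be the number of chords from $x_c$ to $J(e_c)$. Each of the $2m$ oriented arcs has exactly one lift that runs from some $x_c$ to $J(e_c)$. Hence $\sum_cn_c=2m$.

Give that oriented arc the *length* $\log n_c$, and give an unoriented arc the average of its two lengths. The total length is then
$$\ell(\mathcal A)=\frac12\sum_cn_c\log n_c .$$
At most $6te^\lambda$ oriented arcs have length at most $\lambda$. This is the counting half of the argument. We use it in the following form, which follows from the convexity of $x\log x$:
$$\ell(\mathcal A)\ge m\log\frac m{3t}.\tag{2}$$

**Proposition 5.** For every ideal triangulation,
$$\ell(\mathcal A)\le\pi\sqrt{2t\Big(\operatorname{cr}(\mathcal A)+\frac18\sum_cn_c^2\Big)} .$$

*Proof.* A *state* is a pair $(x,e)$ such that, for some initial pair $(x,e')$, the edge $e$ is reached from $e'$ by zero or more successor steps. The edge $e'$ is unique, since $J(e)\subset J(e')$. Also $x\in J(\bar e)$.

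Let $a(x,e)$ and $b(x,e)$ be the numbers of chords from $x$ to $J(e_0)$ and to $J(e_1)$, respectively. Call the state *branching* if both numbers are positive.

Each orbit of states has exactly one representative $(x_c,e)$ with $e$ equal to, or descended from, $e_c$. The descendants of $e_c$ split the $n_c$ endpoints in $J(e_c)$ repeatedly in two, and eventually separate them all. So there are finitely many orbits of branching states. Summing over these orbits gives
$$\sum\varphi(a,b)=\sum_cn_c\log n_c=2\ell(\mathcal A),\qquad\sum ab=\sum_c\binom{n_c}2.\tag{3}$$
The first sum telescopes. The second counts each pair of endpoints at the step where it is separated.

Now group the orbits differently. Let $f$ run over representatives of the $6t$ orbits of directed edges. Each orbit of states has exactly one representative of the form $(x,f)$. For a given $f$, list the branching states $(x_1,f),\dots,(x_k,f)$ with the $x_i$ in counterclockwise order along $J(\bar f)$. Put $a_i=a(x_i,f)$ and $b_i=b(x_i,f)$, and let $Q_f$ be the quantity in Lemma 4.

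Take $i<j$, a chord from $x_i$ to a point $y\in J(f_0)$, and a chord from $x_j$ to a point $y'\in J(f_1)$. The four endpoints are distinct and have cyclic order $x_i,x_j,y,y'$. So the two chords are linked. Their lines in the tree both traverse $f$ and separate immediately afterwards.

The intersection of two lines in a tree is connected. Hence a given pair of chords has at most two directed edges that both lines traverse just before separating, one at each end of the intersection. Such an edge also determines the orientations of the two chords. It follows that $\sum_f\sum_{i<j}a_ib_j$ counts each orbit of linked pairs at most twice. By (1) and (3),
$$\sum_fQ_f\le2\operatorname{cr}(\mathcal A)+\frac14\sum_cn_c^2 .$$
Finally, (3), Lemma 4 and the Cauchy–Schwarz inequality give
$$2\ell(\mathcal A)\le\sum_f\pi\sqrt{2Q_f/3}\le\pi\sqrt{\frac23\cdot6t\sum_fQ_f}=2\pi\sqrt{t\sum_fQ_f}.$$
The last two displays prove the proposition. ∎

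## 3. The lower bounds

We control $\sum n_c^2$ by adding punctures. We may assume that $\operatorname{cr}(\mathcal A)$ is finite. Then, up to homeomorphism, the ends of the arcs at each puncture look like distinct rays.

**Lemma 6.** For every integer $\Delta\ge1$, one can add at most $4m/\Delta$ punctures off the arcs and triangulate the new surface so that $n_c\le\Delta$ for every corner $c$.

*Proof.* Suppose a puncture $v$ has $d>\Delta$ ends of arcs. Divide them into $\lceil d/\Delta\rceil\le2d/\Delta$ groups, each of at most $\Delta$ consecutive ends. In each gap between groups, draw a short segment from $v$ to a new puncture. Choose these *spokes* disjoint from the arcs and from each other, except at $v$.

This adds at most $4m/\Delta$ punctures. The arcs still form an arc system, because a homotopy in the new surface is also a homotopy in $S$. Extend the spokes to an ideal triangulation.

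If $x_c$ lies over a puncture with at most $\Delta$ ends, then $n_c\le\Delta$. Otherwise the far endpoints of the lifted spokes at $x_c$ divide $\partial\mathbb H\setminus\{x_c\}$ into intervals. Since the spokes belong to the triangulation, $J(e_c)$ lies in the closure of one of these intervals.

A lifted arc from $x_c$ crosses no lifted spoke and does not end over a new puncture. So all lifted arcs from $x_c$ to $J(e_c)$ start between the same two consecutive spokes. There are at most $\Delta$ of them. ∎

**Proof of Theorem 3(a).** We may assume $L\ge18$. Apply Lemma 6 with $\Delta=\lceil mL/t\rceil\le2mL/t$. The new surface has Euler characteristic $-t'$, where $t'\le t(1+4/L)\le2t$. Thus $\log(m/3t')\ge L-2$, and $\sum n_c^2\le2m\Delta$. By (2) and Proposition 5,
$$\operatorname{cr}(\mathcal A)\ge\frac{m^2(L-2)^2}{2\pi^2t'}-\frac{m\Delta}4\ge\frac{m^2}{2\pi^2t}\Big((L-2)^2\Big(1-\frac4L\Big)-\pi^2L\Big).$$
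The last bracket is at least $L^2-(8+\pi^2)L\ge L(L-18)$. ∎

**Proof of Theorem 2(a).** We sample vertices, as in the usual probabilistic proof of the crossing lemma.

Let $\psi(x)=x^2\log x\,(\log x-18)$ for $x\ge e^{18}$, and let $\psi=0$ on $[0,e^{18}]$. This function is convex and $\psi(0)=0$. Hence $\Psi(m,t)=t\,\psi(m/t)/(2\pi^2)$ is jointly convex, and it is nonincreasing in $t$. By Theorem 3(a), every arc system has at least $\Psi(m,t)$ crossings.

Take an optimal drawing of $G$. As usual, every crossing involves four distinct vertices. Indeed, a self-crossing can be removed by deleting a loop, and a crossing of adjacent edges by exchanging their initial parts. Note also that $g\ge2D\ge2$.

Put $\delta=1/\log D$, and keep each vertex independently with probability $p=\delta g/(n+g)$. Puncture $\Sigma_g$ at the kept vertices. The edges between them form an arc system, because $G$ is simple. Its parameters $m',t'$ satisfy
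$$\mathbb E\,m'=p^2m=\delta^2gD,\qquad\mathbb E\,t'=2g-2+pn\le(2+\delta)g.$$
It has at least $\Psi(m',t')$ crossings, and this holds trivially if no vertex is kept. Jensen's inequality gives
$$p^4\operatorname{cr}_g(G)\ge\Psi\big(p^2m,(2+\delta)g\big).$$
Let $L=\log\big(\delta^2D/(2+\delta)\big)$. Then $L\ge\log D-2\log\log D-2\ge18$ and $\delta L\le1$. Therefore
$$\operatorname{cr}_g(G)\ge\frac{m^2}{4\pi^2g}\cdot\frac{L(L-18)}{1+\delta/2}\ge\frac{m^2}{4\pi^2g}\,(L-18)^2 ,$$
which proves the claim. ∎

Put $D_0=\min(g,n^2/g)$. For $K_n$, the ratio $D/D_0$ lies between two positive constants. So the lower bound in Theorem 1 follows.

## 4. Drawing the complete graph

Fix $0<\varepsilon<1/10$ and let $D_0\to\infty$. In this section, $C$ denotes constants that depend only on $\varepsilon$. The constants in $O(\varepsilon)$ are absolute. Put
$$h=\lfloor(1-2\varepsilon)g\rfloor,\qquad T=(1+2\varepsilon)\log D_0,\qquad r=\lfloor\varepsilon g/n\rfloor+1 .$$
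We draw on a hyperbolic surface of genus $h$, using $r$ copies of each vertex. The remaining handles are used to merge the copies and to carry a few exceptional edges.

### The surface

**Theorem** (Magee–Puder–van Handel [MPH, Theorem 1.2]). *Let $X_0$ be a closed connected orientable hyperbolic surface with $\lambda_1(X_0)\ge1/4$, and let $\delta>0$. With probability tending to $1$ as $d\to\infty$, a uniformly random cover of $X_0$ of degree $d$ is connected and has $\lambda_1\ge1/4-\delta$.*

The Bolza surface has genus $2$, systole greater than $3$, and $\lambda_1>3$ [Je]. Taking a cover of degree $h-1$, we obtain a surface $X$ of genus $h$ with systole greater than $3$ and $\lambda_1(X)\ge1/4-\varepsilon^2/16$. Its area is $A=4\pi(h-1)$. Let $\mu$ be the normalized area measure. Norms and inner products are those of $L^2(\mu)$.

Let $M_sf(x)$ be the average of $f$ over the endpoints of the geodesics of length $s$ from $x$. The operator $M_s$ is self-adjoint. On a Laplace eigenfunction with eigenvalue $1/4+\tau^2$, it acts by the spherical function
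$$\omega_\tau(s)=\frac1\pi\int_0^\pi(\cosh s+\sinh s\cos\theta)^{-1/2+i\tau}\,d\theta$$
(see [Iw, Chapter 1]). For nonconstant eigenfunctions we have $|\operatorname{Im}\tau|\le\varepsilon/4$, so $|\omega_\tau(s)|\le e^{\varepsilon s/4}\omega_0(s)$. The standard bound $\omega_0(s)=O((1+s)e^{-s/2})$ then gives
$$\|M_sf\|\le Ce^{-(1-\varepsilon)s/2}\|f\|\qquad\text{if }\textstyle\int f\,d\mu=0.\tag{4}$$

### Random paths

An *$s$-walk* from $x$ consists of three geodesic steps:

1. Move to a uniform point of the unit ball about $x$.
2. Move a distance $s$ in a uniform direction.
3. Move to a uniform point of the unit ball about the current point.

Let $W_s^x$ be its law, and let $W_s=\int W_s^x\,d\mu(x)$. The law $W_s$ is invariant under reversal of paths, by the invariance of Liouville measure.

Let $u_x$ be the density of the uniform distribution on the unit ball about $x$. Unit balls are embedded, so $\|u_x\|^2\le Cg$. The endpoint of the walk has the symmetric density $k_s(x,y)=\langle M_su_x,u_y\rangle$. Averaging over unit balls is a contraction of $L^2(\mu)$, so (4) gives
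$$\int(k_s(x,y)-1)^2\,d\mu(y)\le Cg\,e^{-(1-\varepsilon)s},\qquad|k_s(x,y)-1|\le Cg\,e^{-(1-\varepsilon)s/2}.\tag{5}$$

We also use Crofton's formula. On a hyperbolic surface of area $A$, take a geodesic segment of length $s$ with Liouville-distributed initial vector. Its expected number of crossings with a fixed curve of length $\lambda$ is
$$\frac{s\lambda}{2\pi A}\int_0^{2\pi}|\sin\theta|\,d\theta=\frac{2s\lambda}{\pi A}.\tag{6}$$

**Lemma 7.** Let $s\in\{T,3T\}$. Let $\beta$ be a fixed curve made of three geodesic segments, of total length $\lambda\le3T+2$.

(i) A walk with law $W_s$ crosses $\beta$ at most $2(s+2)\lambda/(\pi A)$ times in expectation.

(ii) For every $x$, a walk with law $W_s^x$ crosses $\beta$ at most $CT$ times in expectation.

*Proof.* Under $W_s$, each step has a Liouville-distributed initial vector that is independent of the length of the step. So (i) follows from (6).

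For (ii), cut $\beta$ into $O(T)$ geodesic segments of length at most $1$, and fix one of them, $\sigma$. Cut the walk into its first step, its last step, and the pieces of its long step between consecutive integer times. Almost surely each piece meets $\sigma$ at most once, because the systole exceeds $2$.

The piece starting at time $j$ can meet $\sigma$ only if it starts in the ball $B$ of radius $2$ about the midpoint of $\sigma$. We have $\mu(B)\le C/g$. By (4), this event has probability
$$\langle M_ju_x,\mathbf 1_B\rangle\le C/g+Ce^{-(1-\varepsilon)j/2}.$$
The sum over $0\le j\le3T$ is at most $C$, since $T=O(\log g)$. Summing over $\sigma$ proves (ii). ∎

### The drawing

For each vertex $v$ of $K_n$, choose points $x_{v1},\dots,x_{vr}$, called the *copies* of $v$. All these points are independent with law $\mu$. For $v\ne w$, put
$$Z_s(v,w)=\frac1{r^2}\sum_{i,j}k_s(x_{vi},x_{wj}).$$
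The integral of $k_s$ in either variable is $1$. Hence the $r^2$ terms have mean $1$ and are pairwise uncorrelated. Since $g/r^2\le CD_0$, (5) gives
$$\operatorname{Var}Z_s\le CD_0\,e^{-(1-\varepsilon)s}.$$

Call the pair $vw$ *short* if $Z_T\ge1-\varepsilon$. Call it *long* if it is not short and $Z_{3T}\ge1-\varepsilon$. Otherwise call it *exceptional*. Since $e^{-(1-\varepsilon)T}\le D_0^{-1-\varepsilon/2}$, Chebyshev's inequality gives
$$\Pr(vw\text{ is not short})\le CD_0^{-\varepsilon/2},\qquad\Pr(vw\text{ is exceptional})\le CD_0^{-2}.\tag{7}$$

If $n\le g$, then $D_0=n^2/g$, and the expected number of exceptional pairs is at most $Cg/D_0=o(g)$. If $n>g$, then $D_0=g$, and (5) gives $|k_{3T}-1|\le Cg^{-1/2}$ everywhere. In that case no pair is exceptional once $g$ is large. So in both cases, with probability $1-o(1)$, there are at most $\varepsilon g$ exceptional pairs.

Given the points, draw the remaining pairs independently as follows. Put $s=T$ for a short pair and $s=3T$ for a long pair. Choose $(i,j)$ with probability $k_s(x_{vi},x_{wj})/(r^2Z_s)$. Then draw an $s$-walk from $x_{vi}$ conditioned to end at $x_{wj}$.

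We use $Z_s\ge1-\varepsilon$ and integrate over the copies of $w$. This shows that, conditionally on the copies of $v$, the law of the path restricted to the event that parameter $s$ is used is at most
$$\frac1{1-\varepsilon}\cdot\frac1r\sum_iW_s^{x_{vi}}\tag{8}$$
as a measure. By reversibility, the same holds with $v$ and $w$ exchanged. In particular, almost surely no path has a copy of a vertex in its interior. Without the conditioning, the restricted law is at most $W_s/(1-\varepsilon)$.

### Counting crossings

*Disjoint pairs.* The paths of two disjoint pairs are independent. Condition on one of them and apply Lemma 7(i) to the other. The case in which both pairs are short contributes at most
$$\frac{2(T+2)^2}{(1-\varepsilon)\pi A}$$
to the expected number of crossings. The cases in which some pair is long contribute at most $CD_0^{-\varepsilon/2}T^2/A$: condition on the long one and use (7). There are at most $n^4/8$ choices of two disjoint pairs.

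*Pairs sharing a vertex.* Conditionally on the copies of $v$, the paths of $vw$ and $vw'$ are independent. Apply (8) to both, with indices $i$ and $i'$.

If $i\ne i'$, we average over the independent points $x_{vi},x_{vi'}$ and use Lemma 7(i). If $i=i'$, we use Lemma 7(ii). The expected number of crossings is therefore at most $C(T^2/g+T/r)$. There are at most $n^3$ choices of two such pairs. Since $n\to\infty$, $T\to\infty$ and $nr\ge\varepsilon g$, their total contribution is $o(n^4T^2/g)$.

So the expected number of crossings between distinct paths is at most
$$(1+o(1))\,\frac{n^4T^2}{4(1-\varepsilon)\pi A}\le(1+O(\varepsilon))\,\frac{n^4\log^2D_0}{16\pi^2g}.\tag{9}$$

By Markov's inequality, the number of crossings is at most $1+\varepsilon$ times this bound with probability at least $\varepsilon/(1+\varepsilon)$. Hence some outcome has this property and also has at most $\varepsilon g$ exceptional pairs. Fix such an outcome. Erase loops to make each path simple, and perturb away multiple crossing points. Neither operation increases the count.

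Two vertices of a drawing can be joined without new crossings by an edge running over one new handle. Contracting that edge merges the two vertices. We merge the copies of every vertex in this way, using $n(r-1)\le\varepsilon g$ handles. We then draw each exceptional pair over its own handle.

The result is a drawing of $K_n$ on a surface of genus at most $h+2\varepsilon g\le g$. Since $\varepsilon$ is arbitrary, (9) completes the proof of Theorem 1. ∎

## 5. Other graphs

**Proof of Theorem 2(b).** The lower bound is part (a). For the upper bound, write $\asymp$ for equality up to absolute constant factors. We have
$$D\asymp\min(mg/n^2,\ m/g),\qquad m/n\ge4D\to\infty.$$

Put $s=\min(n,\lceil5m/n\rceil)$ and $k=\lfloor n/s\rfloor$. Then $s\asymp m/n$ and $k\asymp n^2/m$. The union of $k$ disjoint copies of $K_s$ has $M=k\binom s2$ edges, and $M\ge m$. This is clear if $s=n$, and otherwise $M\ge n(s-1)/4\ge m$.

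Put $g'=\lfloor g/k\rfloor$. Since $g/k\asymp mg/n^2\to\infty$, we have $g'\sim g/k$ and $\min(g',s^2/g')\asymp D$. Draw each $K_s$ optimally on its own copy of $\Sigma_{g'}$, and take the connected sum. By Theorem 1, this drawing has
$$(1+o(1))\,\frac{ks^4\log^2D}{16\pi^2g'}=(1+o(1))\,\frac{M^2\log^2D}{4\pi^2g}$$
crossings. A uniformly random set of $m$ edges retains each crossing with probability at most $(m/M)^2$. Choose a set with at most the expected number of crossings, and add isolated vertices to reach $n$. ∎

**Proof of Theorem 2(c).** Place the vertices of $G$ on those of an optimal drawing of $K_n$ by a random bijection. Each crossing survives with probability at most
$$\binom m2\Big/\Big(3\binom n4\Big)\le(1+o(1))\,\frac{4m^2}{n^4}.$$
Since $D_0\ge D\to\infty$, Theorem 1 gives $\operatorname{cr}_g(G)\le(1+o(1))\,m^2\log^2D_0/(4\pi^2g)$. Also $D_0\asymp Dn^2/m$, so $\log D_0\sim\log D$. The lower bound is part (a). ∎

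## 6. Non-homotopic multigraphs in the plane

**Proof of Theorem 3(b).** The plane with $n$ points removed has $t=n-1$, so the lower bound follows from part (a).

For the upper bound, let $Y=\mathbb C\setminus\{0,1\}$. It suffices to find, as $M\to\infty$, a system of $M$ arcs in $Y$ from $1$ to $1$ with at most $(1+o(1))M^2\log^2M/(2\pi^2)$ crossings.

To see this, take $M=\lceil m/(n-1)\rceil$ and lift all the arcs under $\zeta\mapsto\zeta^{n-1}$. This map is a covering of $Y$ by the plane minus $n$ points, namely $0$ and the $(n-1)$-st roots of unity. The $(n-1)M$ lifts form an arc system, because they correspond to distinct orbits of chords under the covering subgroup. They have $n-1$ times as many crossings. Deleting surplus arcs gives the required bound.

Give $Y$ its complete hyperbolic metric, which has area $2\pi$. Fix a small $\varepsilon>0$ and put $T=(1+\varepsilon)\log M$. Implied constants may depend on $\varepsilon$, except in $O(\varepsilon)$.

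Let $Y_0$ be the complement of disjoint horocyclic cusp neighbourhoods of total area $\varepsilon$. Let $Y_1$ be the neighbourhood of $Y_0$ of radius $2\log T$. The standard description of a cusp gives three facts:

* The $1$-neighbourhood of $Y\setminus Y_1$ has area $O(T^{-2})$.
* The injectivity radius on $Y_1$ is $\Omega(T^{-2})$.
* There is a $T^2$-Lipschitz retraction $Y_1\to Y_0$.

Take a geodesic segment $\sigma$ of length $T$ with Liouville-distributed initial vector. Condition on the event that $\sigma\subset Y_1$ and both of its ends lie in $Y_0$. By checking the positions at integer times, we see that this event has probability at least $1-\varepsilon$ for large $T$.

Fix a point $o$ on the boundary of $Y_0$ at the cusp $1$, and let $R$ be the ray from $o$ straight into that cusp. Join the ends of $\sigma$ to $o$ by shortest geodesics. This gives an element $\gamma\in\pi_1(Y,o)$. Adding $R$ at both ends gives a random arc from $1$ to $1$.

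*Homotopy classes.* Each value of $\gamma$ has probability $O(e^{-T})$. Indeed, given the initial point of $\sigma$, its lifted endpoint must lie within bounded distance of a prescribed point of $\mathbb H$. This confines the initial direction to a set of measure $O(e^{-T})$.

The homotopy class of the arc corresponds, up to inversion, to the double coset $\langle z\rangle\gamma\langle z\rangle$, where $z$ is the loop around the cusp $1$. By the retraction, $\gamma$ has word length $O(T^3)$ in a fixed free basis containing $z$. A double coset contains $O(T^6)$ elements of such length. So every homotopy class of arcs, including the inessential one, has probability $O(T^6e^{-T})$.

Sample $\lceil(1+\varepsilon)M\rceil$ arcs independently. The expected number that are inessential or homotopic to an earlier one is $O(M^2T^6e^{-T})=o(M)$.

*Crossings.* Perturb the arcs slightly, keeping the copies of $R$ parallel. For two of the arcs, (6) shows that their long segments cross at most $T^2/((1-\varepsilon)\pi^2)$ times in expectation.

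The remaining parts of an arc have length $O(\log T)$ inside $Y_1$. By (6) they cross the other long segment $O(T\log T)$ times in expectation. They cross the remaining parts of the other arc $O(1)$ times.

Finally, each arc has $O(T^6)$ self-crossings, as one sees by cutting its part in $Y_1$ into $O(T^3)$ segments shorter than the injectivity radius.

The expected total is therefore at most $(1+O(\varepsilon))M^2\log^2M/(2\pi^2)$. By Markov's inequality, as in Section 4, some outcome satisfies a bound of the same form and contains $M$ essential, pairwise non-homotopic arcs. Since $\varepsilon$ is arbitrary, the proof is complete. ∎

## References

[ABG] T. Aougab, I. Biringer, J. Gaster, *Packing curves on surfaces with few intersections*, Int. Math. Res. Not. (2019), 5205–5217.

[Ap] T. Apostol, *Introduction to Analytic Number Theory*, Springer, 1976.

[AS] T. Aougab, J. Souto, *Counting curve types*, Amer. J. Math. 140 (2018); arXiv:1606.06067.

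[Ba] M. Balko, *Proof of the Harary–Hill conjecture: an exposition*, arXiv:2610.34444.

[GK] K. Golubev, A. Kamber, *Cutoff on hyperbolic surfaces*, Geom. Dedicata 203 (2019).

[HMP] A. Hubard, A. de Mesmay, H. Parlier, *Crossing numbers of dense graphs on surfaces*, arXiv:2506.09974.

[HP] A. Hubard, H. Parlier, *Crossing number inequalities for curves on surfaces*, arXiv:2504.00916.

[Iw] H. Iwaniec, *Spectral Methods of Automorphic Forms*, 2nd ed., Amer. Math. Soc., 2002.

[Je] F. Jenni, *Über den ersten Eigenwert des Laplace-Operators auf ausgewählten Beispielen kompakter Riemannscher Flächen*, Comment. Math. Helv. 59 (1984).

[MPH] M. Magee, D. Puder, R. van Handel, *Strong convergence of uniformly random permutation representations of surface groups*, arXiv:2504.08988.

[OAI] OpenAI, *The crossing number of complete graphs*, preprint, September 2026, github.com/openai/math.

[Pa] H. Parlier, *Counting curves with bounded intersection*, arXiv:2610.32723.

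[PTT] J. Pach, G. Tardos, G. Tóth, *Crossings between non-homotopic edges*, arXiv:2006.14908.

[SSSV] F. Shahrokhi, O. Sýkora, L. A. Székely, I. Vrt'o, *Drawings of graphs on surfaces with few crossings*, Algorithmica 16 (1996).

[Su] T. Sun, *On Kainen's conjectures on surface crossing numbers*, arXiv:2405.06118.

[To] T. Torkaman, *Entropy and self-intersection number of geodesic currents on compact hyperbolic surfaces*, arXiv:2604.05174.
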